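\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\BV}{\operatorname{BV}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\td}{\operatorname{td}}
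\newcommand{\step}[1]{\medskip\noindent{\bf Step #1:}}

\begin{document}

\begin{center}
{\LARGE\bf Zero-cycles on hyperk\"ahler manifolds with Lagrangian
fibrations and the Beauville--Voisin conjecture\\[4mm]}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\small\hspace{0.10\linewidth}
\begin{minipage}[t]{0.85\linewidth}
{\bf Abstract.}
Let $X$ be a projective hyperk\"ahler manifold with a Lagrangian fibration
over projective space. We prove that the zero-cycles on $X$ which are
polynomials in divisors and Chern classes are all proportional in the
rational Chow group. This is the Beauville--Voisin conjecture for zero-cycles
on $X$. No assumption is made on the deformation type or on the singular
fibers. The main step is a description of rational equivalence on an
arbitrary singular fiber. It also gives Voisin's conjecture on coisotropic
subvarieties for all Lagrangian fibrations of the known deformation types.
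\end{minipage}}

\section{Introduction}

The group of zero-cycles on a projective K3 surface is infinite-dimensional.
Nevertheless, as A.~Beauville and C.~Voisin discovered in \cite{BV}, the second
Chern class and all products of two divisors lie on a single line in this group.
Beauville \cite{Be2} proposed a generalization of the statement about divisors to
projective hyperk\"ahler manifolds, and Voisin \cite{V1} extended it to
Chern classes. We take Chow groups with rational coefficients, and write
$\BV^*(X)\subset\CH^*(X)$ for the subring generated by divisors and the Chern
classes of $T_X$. The {\bf Beauville--Voisin conjecture} says that $\BV^*(X)$
injects into cohomology. For zero-cycles, it says that $\BV^{2n}(X)$ is
one-dimensional, where $2n=\dim X$.

The conjecture has been checked on explicit models. These include Hilbert schemes
of K3 surfaces in low dimension and Fano varieties of lines \cite{V1}, generalized
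Kummer varieties \cite{Fu}, and certain other families of fourfolds \cite{Ak,Maz}.
Results valid for an arbitrary deformation type come from Lagrangian fibrations.
U.~Rie\ss{} \cite{Ri2} deduced the part of the conjecture about divisors
from the SYZ conjecture, whenever $X$ has an isotropic divisor class.
H.-Y.~Lin \cite{Lin} attached a distinguished zero-cycle to a polarized
Lagrangian fibration, and Voisin \cite{V3} studied the relations among divisors
which control its dependence on the polarization. Concerning Chern classes,
Voisin \cite{V4} proved that certain products of Chern classes and powers of the
Lagrangian divisor vanish in the Chow ring. A conjectural framework for such
relations is given in \cite{BMSY}. To our knowledge, it was not known in this
generality that the top Chern class is a multiple of Lin's cycle.

We prove the following.

\begin{theorem}\label{main}
Let $X$ be a projective hyperk\"ahler manifold of dimension $2n$ which admits a
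Lagrangian fibration $\pi\colon X\to\PP^n$. Then $\BV^{2n}(X)$ is spanned by the
degree one class
\[
o_X:=\frac{\td_{2n}(T_X)}{n+1}\in\CH_0(X).
\]
\end{theorem}

A smooth base of a Lagrangian fibration is always $\PP^n$ \cite{Hw}.
The recent preprints \cite{O1,O2,EM} show that the base is always smooth and prove
the SYZ conjecture. We use them only to remove the fibration from the statement.

\begin{corollary}\label{cor}
The Beauville--Voisin conjecture for zero-cycles holds for every projective
hyperk\"ahler manifold with $b_2\geq5$ which has a non-zero isotropic divisor class.
In particular, it holds whenever the Picard number is at least $5$.
\end{corollary}

We do not prove the conjecture for cycles of positive dimension, nor for
manifolds without an isotropic divisor class.

One step of the proof has a parallel in the paper \cite{KV} of L.~Kamenova and M.~Verbitsky.
They use the duality between the fiber and base directions of $\pi$ to show that a
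Lagrangian subvariety cuts smooth fibers in translates of a subtorus. This subtorus
is parallel for the Gauss--Manin connection, and is therefore constrained by
monodromy. A similar picture holds for rational equivalence classes of points on
a singular fiber. After semistable reduction, a general class is made of translates
of a subtorus, and the quotient by this subtorus is locally constant. The duality
forces the local monodromy of the quotient to be generated by reflections. A
non-trivial reflection would produce more rational equivalences, so the monodromy
is trivial. It follows that certain points of the singular fibers, which we call
central, all have the same class (Section \ref{sec3}). In Section \ref{sec4} we
write every element of $\BV^{2n}(X)$ as a combination of central points.

\section{Lagrangian fibrations and zero-cycles}

From now on $\pi\colon X\to B=\PP^n$ is as in Theorem \ref{main}. The case $n=1$ is
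in \cite{BV}, so we assume $n\geq2$. The map $\pi$ is flat \cite{Ma1}. We denote its
fibers by $X_b$ and the symplectic form by $\sigma$. We put $L=\pi^*\cO(1)$, and fix an
ample line bundle $H$ on $X$ and a hypersurface $\Delta\subset B$ containing the
critical values of $\pi$. Commutative groups and their actions are written additively.

\subsection{Translations of the fibers}

A covector $\eta\in T_b^*B$ defines a vector field $v_\eta$ along $X_b$ by
$\sigma(v_\eta,\cdot)=\pi^*\eta$. For fibrations with integral fibers, the following
theorem goes back to \cite{AF}.

\begin{theorem}[de Cataldo--Kim--Schnell, {\cite[Theorem A and \S3]{dCKS}}]
There is a smooth quasi-projective commutative group scheme $P\to B$ with connected
fibers and Lie algebra $T^*B$, which acts on $X$ over $B$. The action integrates
the fields $v_\eta$, and is faithful on each scheme-theoretic fiber.
\end{theorem}

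Let $A_b$ be the maximal abelian quotient of $P_b$, and put $a(b)=\dim A_b$.
Stabilizers in $P_b$ are affine. Indeed, an anti-affine subgroup which fixes a point
acts trivially on all infinitesimal neighbourhoods of this point. Its fixed scheme
is therefore open and closed in the connected scheme $X_b$.

The next lemma is the form of the duality \cite[Lemma 3.3]{KV} which we need.
Its second part is Ng\^o's $\delta$-regularity \cite{Ngo}; see also \cite{AF,V4}.

\begin{lemma}\label{dual}
For $x\in X_b$, the Lie algebra of the stabilizer of $x$ is
$(d\pi(T_xX))^\perp\subset T^*_bB$. The set $\{b\mid a(b)\leq k\}$ is closed and has
dimension at most $k$.
\end{lemma}

\begin{proof}
The first assertion follows from $\sigma(v_\eta,w)=\eta(d\pi(w))$. Thus the orbit of
$x$ has dimension $\operatorname{rk}d\pi_x$. Every orbit in $X_b$ has dimension at
least $a(b)$, and closed orbits have dimension $a(b)$. So our set is the image of
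$\{\operatorname{rk}d\pi\leq k\}$, and Sard's theorem applies.
\end{proof}

\begin{remark}\label{pic}
Let $Q$ be a connected commutative algebraic group with maximal abelian quotient $A$.
Then $\Pic(A)\to\Pic(Q)$ is surjective. Its kernel consists of the bundles
$c(\chi)\in\Pic^0(A)$ associated with the characters $\chi$ of $\ker(Q\to A)$.
\end{remark}

\subsection{Families of zero-cycles}

\begin{definition}
A {\bf family} on a smooth quasi-projective variety $W$ is a map
$\rho\colon W\to\CH_0(X)$ obtained by restricting a class in $\CH^{2n}(W\times X)$
to the fibers $\{w\}\times X$. A subvariety of $W$ is {\bf constant} if $\rho$ is
constant on it.
\end{definition}

We use the following standard facts freely (see \cite{V5}). Two families agree on a
countable union of closed subvarieties. In particular, if they agree at a very general
point, they agree everywhere. A rational map $W\dashrightarrow X$ defines a family,
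whose value at $w$ is the class of the limit along any curve through $w$ meeting the
domain of the map. Rational curves are constant. A family which is constant on the
fibers of a smooth surjective morphism descends to the target.

Hence a family on a connected commutative group descends to its maximal abelian
quotient. By \cite{Bl,Be1}, it is invariant under translation by torsion points, and
$k\mapsto\rho(ky)$ is a polynomial of degree at most the dimension of this quotient.

The following lemma is essentially due to Roitman \cite{Ro}.

\begin{lemma}\label{roit}
Let $\rho$ be a family on an irreducible variety $W$. There is a rational fibration
$W\dashrightarrow W'$ whose fiber through a very general point is the largest
irreducible constant subvariety through this point. Put $d(\rho)=\dim W'$.
If $\rho_1(W_1)\subset\rho_2(W_2)$, then $d(\rho_1)\leq d(\rho_2)$.
\end{lemma}

\begin{proof}
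Constant subvarieties are parametrized by countably many varieties. So if two of them,
$Z_1$ and $Z_2$, pass through a very general point, then $Z_2$ moves in a covering family
of constant subvarieties. Its deformations through the points of $Z_1$ sweep out an
irreducible constant subvariety containing both $Z_1$ and $Z_2$. This proves the first
assertion.

For the second, we may take $W_2$ projective. A general complete intersection
$W_2'\subset W_2$ of dimension $d(\rho_2)$ meets every limit of fibers, so
$\rho_2(W_2')=\rho_2(W_2)$. By countability, $W_1$ is dominated by an irreducible
subvariety of $W_1\times W_2'$ on which $\rho_1=\rho_2$. Its fibers over $W_2'$ cover $W_1$
by constant subvarieties of codimension at most $d(\rho_2)$.
\end{proof}

\subsection{Central points}

A point $e$ of a smooth fiber $F$ is a {\bf centre} if $H|_F$ is symmetric when $e$
is taken as the origin. The centres form a finite \'etale cover of $B\setminus\Delta$.
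Two centres in the same fiber differ by a torsion point, whose order divides a fixed
integer $m_0$. By \cite{Be1}, the cycle $(H|_F)^n$ is a multiple of $[e]$. Therefore all
centres have the same class in $\CH_0(X)$, namely Lin's class \cite{Lin}
\[
o_H:=\frac{H^n\cdot L^n}{\deg(H^n\cdot L^n)}.
\]

Fix $m>1$ with $m\equiv1\pmod{m_0}$. The formula $e+y\mapsto e+my$ defines a rational
self-map of $X$, hence an operator $\phi$ on $\CH_0(X)$. Writing
$[e+ky]=\sum_{s=0}^nk^sz_s$, we find $\phi z_s=m^sz_s$. Points of smooth fibers generate
$\CH_0(X)$, so $\phi$ is diagonalizable with eigenvalues among $1,m,\dots,m^n$.
For $k\geq1$, let $\phi_k$ act on the $m^s$-eigenspace as $k^s$. This operator is
invertible and is a polynomial in $\phi$, so it takes families to families. It satisfies
\begin{equation}\label{phik}
\phi_k[e+y]=[e+ky],\qquad \phi_k\,o_H=o_H.
\end{equation}

\begin{definition}
For $x\in X_b$, let $H_x$ be the pullback of $H$ under the orbit map $P_b\to X_b$,
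$g\mapsto x+g$. The point $x$ is {\bf central} if $[-1]^*H_x=H_x$ in $\Pic(P_b)\otimes\Q$.
\end{definition}

On a smooth fiber, the central points are the translates of a centre by torsion points.
If $a(b)=0$, all points of $X_b$ are central.

\section{Rational equivalence on singular fibers}\label{sec3}

\subsection{Statement of the result and semistable reduction}

Hwang and Oguiso \cite{HO} described the fiber over a general point of the discriminant
in terms of an abelian variety of dimension $n-1$ and chains of curves. The following
theorem applies to every fiber.

\begin{theorem}\label{fibers}
(i) Every central point of $X$ has class $o_H$.

(ii) Every point of $X_b$ lies on a subvariety of dimension at least $n-a(b)$ whose points
are all rationally equivalent in $X$.
\end{theorem}

For $b\notin\Delta$ this is clear, so fix $b\in\Delta$. Let $\Pi\subset B$ be a general plane
through $b$, and let $U\subset\Pi$ be a small ball around $b$. Put $U^0=U\setminus\Delta$ and
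$V=H_1(F,\Q)$, where $F$ is a fiber over $U^0$. The class $c_1(H)$ is a symplectic form
on $V$, preserved by $\pi_1(U^0)$.

The group $H_1(P_b,\Z)$ is the kernel of the exponential map $T_b^*B\to P_b$. Since
$\exp\colon T^*B\to P$ is a local isomorphism, each element of the kernel extends uniquely to
a $1$-form $\eta$ near $b$ with $\exp\eta=0$. This embeds $H_1(P_b,\Q)$ into $V$. The same
construction applies to any smooth group scheme extending the family of abelian varieties.

\begin{claim}\label{inv}
The space of $\pi_1(U^0)$-invariants in $V$ is $H_1(P_b,\Q)$.
\end{claim}

\begin{proof}
By the local Lefschetz theorem \cite{HL}, we may compute the invariants on
$U'\setminus\Delta$, where $U'$ is a small ball in $B$. An integral invariant class is a
holomorphic $1$-form $\eta$ on $U'\setminus\Delta$ with $\exp\eta=0$. We have to extend it to $U'$.

Contracting the class with $c_1(H)$ gives an invariant element of $H^1(F,\Q)$. By the
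local invariant cycle theorem \cite[6.2.9]{BBD}, it comes from $H^1(\pi^{-1}(U'),\Q)$. It
therefore defines a section of $R^1\pi_*\cO_X$ over $U'$. Contraction of the fields $v_\eta$
with $c_1(H)$ gives a map $\Omega^1_B\to R^1\pi_*\cO_X$, which takes $\eta$ to a constant multiple of
this section. The map is invertible outside $\Delta$. Its source and target are isomorphic
vector bundles on $B$ \cite{Ma2}, so it is invertible everywhere. Hence $\eta$ extends.
\end{proof}

Choose a finite \'etale Galois cover of $\Pi\setminus\Delta$ over which there is a section $e$ of
centres and the $3$-torsion of $P$ is constant. Compactify it equivariantly to a smooth
projective surface $S\to\Pi$, with simple normal crossing boundary, such that the preimage of $b$
is purely one-dimensional. The pullback of $P|_{\Pi\setminus\Delta}$ extends uniquely to a
semi-abelian scheme $\cG\to S$ \cite[I.2.7, V.6.7]{FC}, and the Galois group acts on $\cG$.
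Let $C\subset S$ be a connected component of the preimage of $b$, and let $\Gamma$ be its stabilizer
in the Galois group. Let $\tilde U$ be the component of the preimage of $U$ containing $C$. The
inclusion $C\subset\tilde U$ is a homotopy equivalence, and $\tilde U\to U$ restricts over $U^0$ to
a Galois cover $\tilde U^0\to U^0$ with group $\Gamma$.

Consider a discrete valuation ring mapping to $S$, with generic point outside the boundary.
Over this ring $\cG$ is the identity component of the N\'eron model \cite[7.4]{BLR}. So every
point of the generic fiber has a multiple which extends to a section of $\cG$. Also, the identity of
the generic fiber extends to a homomorphism
\begin{equation}\label{hmap}
h\colon P\longrightarrow\cG .
\end{equation}
On the special fibers $h$ is injective on $H_1$, since both homology groups embed compatibly into
that of a nearby smooth fiber.

Let $\rho$ be the family on $\cG$ defined by the rational map $y\mapsto e+y$ to $X$. It is
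$\Gamma$-invariant, because centres differ by torsion points. By \eqref{phik},
\begin{equation}\label{rhok}
\rho(ky)=\phi_k\rho(y),\qquad\rho(0)=o_H .
\end{equation}

\begin{lemma}\label{image}
For every $u\in C$ we have $\rho(\cG_u)=\{[x]\mid x\in X_b\}$.
\end{lemma}

\begin{proof}
The inclusion $\subset$ is clear. Let $x\in X_b$. By flatness, there are a smooth pointed curve
$(T,0)\to(S,u)$, not mapping into the boundary, and a lift $x(t)$ of $T$ to $X$ with $x(0)=x$.
Write $x(t)=e(t)+g(t)$ for $t\neq0$. Some multiple $kg$ extends to a section of $\cG_T$. If $y\in\cG_u$ is
its value at $0$, then
\begin{equation}\label{limit}
\phi_k[x]=\rho(y).
\end{equation}
Choose $y'\in\cG_u$ with $ky'=y$. Then $[x]=\rho(y')$ by \eqref{rhok}.
\end{proof}

\subsection{Subtori and their monodromy}

\begin{proposition}\label{quot}
There are an abelian variety $R$, a family $\rho_R$ on $R$ with $d(\rho_R)=\dim R$, and a
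$\Gamma$-invariant homomorphism $p\colon\cG|_C\to R$, surjective on every fiber, such that
$\rho=\rho_R\circ p$ on $\cG|_C$.
\end{proposition}

\noindent{\bf Proof. Step 1:}
By Lemmas \ref{roit} and \ref{image}, the number $d:=d(\rho|_{\cG_u})$ is independent of $u\in C$.
The fibration of $\cG_u$ given by Lemma \ref{roit} is preserved by all torsion translations.
These are Zariski dense, so its tangent distribution is translation invariant. Its fibers are
therefore the cosets of a connected subgroup $N_u$. This subgroup contains the maximal torus, so
$R_u:=\cG_u/N_u$ is an abelian variety of dimension $d$. The family $\rho$ descends to $R_u$, and
\begin{equation}\label{rigid}
\text{no curve in $R_u$ has all its translates constant.}
\end{equation}

\step{2}
We show that $R_u$ is locally constant up to isogeny. Let $C_1$ be an irreducible component of $C$.
By the same lemmas, $d(\rho|_{\cG_{C_1}})=d$. So the maximal constant subvariety of $\cG_{C_1}$ through a
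very general point has dimension $n+1-d$. It dominates $C_1$, and it meets the fiber through this point
along a coset of $N_u$. Hence, over a dense open set $C_1^0\subset C_1$, the quotients $R_u$ for very
general $u$ form an abelian scheme $\cR$. This scheme is fibered by constant curves dominating $C_1^0$.

Lift a nowhere vanishing vector field on $C_1^0$ along these curves, shrinking $C_1^0$ as needed. We obtain
a rational vector field $v$ on $\cR$. It is invariant under torsion translations, and by \eqref{rhok} also
under multiplication by $2$. The first property shows that the poles of $v$ miss a general fiber. The second
shows that $v$ is tangent to the zero section. The flow of $v$ therefore identifies nearby fibers of $\cR$ as
polarized abelian varieties, and it preserves $\rho$.

It follows that $\cR$ becomes a product with fiber $R_1$ over a finite Galois cover $C_1'\to C_1$, and that $\rho$
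comes from a family $\rho_1$ on $R_1$. The rational map $p_1\colon\cG_{C_1'}\dashrightarrow R_1$ is a morphism, because its
source is smooth and its target is abelian. The identity $\rho=\rho_1\circ p_1$ holds everywhere by
specialization. Since $d(\rho|_{\cG_u})=d$ for {\em every} $u$, the map $p_1$ is surjective on every fiber, and its
kernel has identity component $N_u$. An inertia element of $C_1'\to C_1$ acts trivially on a fiber of $\cG_{C_1'}$, hence
trivially on $R_1$. So $p_1$ is defined locally on $C_1$ in the analytic topology.

Doing this on every component, we see that the spaces $H_1(R_u,\Q)$ form a local system $\cH$ on $C$. It is a
$\Gamma$-equivariant quotient of the sheaf with stalks $H_1(\cG_u,\Q)$. Its parallel transport is given by
quasi-isogenies which preserve $\rho$.

\step{3}
We show that $\cH$ is equivariantly trivial. Extend it to an equivariant local system on $\tilde U$. Its
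restriction to $\tilde U^0$ descends to $U^0$. Since $U$ is a ball, $\pi_1(U^0)$ is generated by meridians around
the branches of $\Delta\cap U$. Let $D\subset\tilde U$ be a curve lying over such a branch. Let $\gamma\in\Gamma$ generate its
inertia group, and take $u\in D\cap C$. The monodromy of the meridian is conjugate to the action of $\gamma$ on $\cH_u$.

Let $s\in D$ be general, with image $b'\in\Delta$. As $\Pi$ is general, Lemma \ref{dual} gives $a(b')\geq n-1$.
The homomorphism $h\colon P_{b'}\to\cG_s$ of \eqref{hmap}, taken at the generic point of $D$, is injective on $H_1$.
So its image has dimension at least $n-1$. This image is fixed by $\gamma$, because $P$ is defined over $B$. Thus
$\gamma-1$ has rank at most one on $\Lie\cG_s$, and by continuity also on $\Lie\cG_u$.

Suppose that $\gamma$ acts non-trivially on $R_u$. Then $E=(\gamma-1)R_u$ is an elliptic curve with $E/\gamma\cong\PP^1$.
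Every translate of $E$ has the form $r+E$ with $\gamma r=r$. The restriction of $\rho$ to it is $\gamma$-invariant, so it
descends to $\PP^1$ and is constant. This contradicts \eqref{rigid}. Hence all meridians act trivially, and $\cH$ has a
basis of $\Gamma$-invariant flat sections.

Take for $R$ an abelian variety with $H_1(R,\Q)=H^0(C,\cH)$, whose lattice contains the images of all $H_1(\cG_u,\Z)$.
The maps of Step 2 then glue to the required $p$. \qed

\begin{proposition}\label{orth}
For $u\in C$, the map $p_*\colon H_1(\cG_u,\Q)\to H_1(R,\Q)$ vanishes on the classes which are orthogonal in $V$ to
$H_1(P_b,\Q)$.
\end{proposition}

\noindent{\bf Proof. Step 1:}
Let $\cX\to S$ be a smooth projective compactification of $\cG$, in which the reduced preimage $Y$ of $C$ is a simple
normal crossing divisor. By the N\'eron property, there is an $m\geq1$ such that multiplication by $m$, viewed as a
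rational map $\cX\dashrightarrow\cG$, is defined at the generic point of each component $D$ of $Y$. Composing with $p$ gives a
rational map $f_D\colon D\to R$. It is a morphism, since $D$ is smooth.

Let $\rho^+$ be the family on the smooth variety $\cX\times_S\cG$ defined by $(x,y)\mapsto e+x+y$. At a general point of
$D\times_S\cG$, formula \eqref{rhok} gives
\[
\phi_m\rho^+(x,y)=\rho_R\bigl(f_D(x)+m\,p(y)\bigr).
\]
By specialization this holds on all of $D\times_S\cG$. The left side does not involve $D$, and $p$ is surjective on fibers.
So for $x\in D\cap D'$, translation by $f_D(x)-f_{D'}(x)$ preserves $\rho_R$. Since $d(\rho_R)=\dim R$, the map $f_D-f_{D'}$ is locally
constant on $D\cap D'$.

\step{2}
Near any $x\in Y$, the maps $f_D-f_D(x)$ with $D\ni x$ therefore glue to a continuous map to $R$. This map lifts to
$\Lie R=H_1(R,\R)$. Any two such lifts differ by a locally constant function. The resulting cocycle defines a homomorphism
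\[
\alpha\colon H_1(Y,\R)\longrightarrow H_1(R,\R),
\]
whose restriction to each $H_1(D,\R)$ is $f_{D*}$. The preimage of $\tilde U$ in $\cX$ retracts onto $Y$. So $\alpha$ induces a
$\pi_1(\tilde U^0)$-invariant map $V\to H_1(R,\R)$, which equals $mp_*$ on $H_1(\cG_u,\Q)$ for every $u\in C$.

Average this map over $\Gamma$. The result is $\pi_1(U^0)$-invariant. Since $p$ is $\Gamma$-invariant, it still equals $mp_*$ on
$H_1(\cG_u,\Q)$. An invariant map vanishes on $\sum_\gamma(\gamma-1)V$, where $\gamma$ runs through $\pi_1(U^0)$. This subspace is the
symplectic orthogonal of the invariants, and Claim \ref{inv} finishes the proof. \qed

\subsection{Proof of Theorem \ref{fibers}}

\noindent{\bf Step 1:}
Fix $u\in C$ and $x\in X_b$, and take $T$, $g$, $k$, $y$ as in the proof of Lemma \ref{image}. Let $A$ be the abelian quotient of
$\cG_u$. Extend the symmetric bundle $H$ from the generic fiber to a line bundle $\cL$ on $\cG_T$. Its restriction to $\cG_u$ is the
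pullback of an ample bundle $\theta$ on $A$ \cite[Chapter II]{FC}. Let $\lambda\colon A\to\Pic^0(A)$ be the associated isogeny.

The map \eqref{hmap} induces $\bar h\colon A_b\to A$. Denote by $A'$ the identity component of the kernel of
$\bar h^*\circ\lambda\colon A\to\Pic^0(A_b)$. The form $c_1(H)$ on $H_1(\cG_u,\Q)$ is the pullback of $c_1(\theta)$. Hence the preimage of
$H_1(A',\Q)$ in $H_1(\cG_u,\Q)$ is orthogonal to $H_1(P_b,\Q)$. By Proposition \ref{orth}, $p$ factors through $A/A'$. So $\rho$, viewed as a family
on $A$, is invariant under $A'$, and
\[
d(\rho|_{\cG_u})\leq\dim A/A'\leq a(b).
\]
Apply Lemmas \ref{roit} and \ref{image} to a resolution of any component of $X_b$. We find that the component is covered by constant
subvarieties of dimension at least $n-a(b)$. Passing to limits gives (ii).

\step{2}
We recall Mumford's uniformization \cite[Chapters II, III]{FC}. It provides a period lattice $\Lambda$ and a homomorphism
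$c'\colon\Lambda\to A$. The group $\lambda(c'(\Lambda))$ has finite index in the group of the bundles $c(\chi)$, where $\chi$ runs through the characters of the
torus of $\cG_u$.

After a finite base change, $\cG_T$ is open in a regular projective model whose special fiber has the following form
\cite[Theorems 3.5 and 4.2]{Ku}. It is the quotient by $\Lambda$ of a scheme $\tilde M\supset\cG_u$, equipped with a map $\tilde M\to A$ extending the
projection of $\cG_u$. The fibers of this map are connected unions of complete toric varieties, and $\ell\in\Lambda$ covers the translation by $c'(\ell)$.

Since the model is regular, $\rho$ extends to it. The pullback of $\rho$ to $\tilde M$ is $\Lambda$-invariant and constant on the fibers over $A$.
Therefore $\rho$ on $A$ is invariant under translation by $c'(\Lambda)$.

\step{3}
Now let $x$ be central. On the generic fiber of $P_T$, the theorem of the square gives
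\[
k\bigl(H_{x(t)}-[-1]^*H_{x(t)}\bigr)=2\,h^*\bigl(t_{kg}^*\cL-\cL\bigr),
\]
where $t_{kg}$ denotes translation. Both sides are defined on all of $P_T$. The special fiber of $P_T$ is irreducible and principal, so the
equality also holds on $P_b$. There the left side is torsion. Thus $\bar h^*\lambda(\bar y)$ becomes torsion in $\Pic(P_b)$, where $\bar y\in A$ is the image of $y$.

Since $h$ is injective on $H_1$, the maximal torus of $P_b$ maps to that of $\cG_u$ with finite kernel. So every character of $\ker(P_b\to A_b)$ has a
multiple which comes from the torus of $\cG_u$. By Remark \ref{pic}, there are an integer $k_1\geq1$ and a character $\chi$ with
$\lambda(k_1\bar y)-c(\chi)\in\ker\bar h^*$. Hence $k_2\bar y\in A'+c'(\Lambda)$ for some $k_2\geq1$. Formula \eqref{limit} and Steps 1 and 2 now give
\[
\phi_{k_2}\phi_k[x]=\rho(k_2y)=\rho(0)=o_H .
\]
The operators on the left are invertible and fix $o_H$. So $[x]=o_H$, which proves (i). \qed

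\section{Chern classes and central points}\label{sec4}

\subsection{Equivariant zero-cycles}

Let $J\to B$ be the group scheme of first jets of local sections of $P$. It is smooth and commutative, and is an extension of $P$ by a vector group.
A local section of $P$ defines a local automorphism of $X$, whose differential at $x$ depends only on the first jet of the section at $\pi(x)$.
So $J$ acts on $T_X$. Note that $\Pic(J_b)=\Pic(P_b)$.

\begin{definition}
A {\bf $J$-variety} is a normal irreducible projective variety $W$ with a morphism $f\colon W\to X$ and an action of $J$ over $B$, such that
$f(w+g)=f(w)+kg$ for a fixed integer $k\geq1$. A $\Q$-line bundle on $W$ is {\bf admissible} if it has the form $\mu f^*H+M$, where $\mu\in\Q$ and
$M$ is a rational combination of $J$-linearized line bundles.
\end{definition}

Since $J$ is smooth over $B$, its actions pass to closures of invariant locally closed subsets and to normalizations. Since its fibers are connected,
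every irreducible component of an invariant closed subset is invariant.

\begin{proposition}\label{local}
Let $W$ be a $J$-variety of dimension $\nu$, and let $\xi_1,\dots,\xi_\nu$ be admissible. Then $f_*(\xi_1\cdots\xi_\nu)\in\Q\,o_H$.
\end{proposition}

\noindent{\bf Proof. Step 1:}
We use induction on $\nu$. By polarization, it suffices to consider $\xi^\nu$, where $\xi=\mu f^*H+M$ and $\mu\neq0$.

Let $w\in W$ lie over $b$. Its stabilizer in $J_b$ is affine. So its orbit is a commutative group whose abelian quotient is isogenous to $A_b$.
The pullback of $\xi$ to $J_b$ is $\mu\,[k]^*H_{f(w)}$. The cohomology class of $H_x$ does not depend on $x\in X_b$, since $X_b$ is connected.
Taking $x$ in a closed orbit, we see that it comes from an ample class on $A_b$. Hence the restriction of $\xi$ to the orbit of $w$ comes from a
non-degenerate $\Q$-line bundle on its abelian quotient. We can therefore move $w$ within its orbit so that this restriction is symmetric about $w$.
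Then $f(w)$ is central.

\step{2}
Let $r$ be the dimension of a general orbit. Choose a subvariety of dimension $\nu-r$ meeting the general orbit, and apply Step 1 at its geometric generic
point. We obtain a projective variety $Z$ of dimension $\nu-r$ and a morphism $z\colon Z\to W$ with two properties. The orbits of the points $z(t)$ sweep out a dense
subset of $W$, and $\xi$ is symmetric about $z(t)$ on the orbit for generic $t$.

Replace $W$ by the normalized closure of $\{(z(t)+g,t)\}$ in $W\times_BZ$. This is a generically finite cover, so the cycle $f_*\xi^\nu$ is only multiplied by a positive
integer. Now $W$ maps to $Z$. Over a dense open set of $Z$, the orbits of the points $z(t)$ form a group scheme $Q$, which is open and invariant in $W$.
Let $a$ and $\tau$ be the abelian and toric ranks of its fibers, so that $a+\tau\leq r\leq\nu$.

If $a=\nu$, then $Z$ is a point and $W=Q$ is an abelian variety on which $\xi$ is symmetric. So $\xi^\nu$ is a multiple of the origin \cite{Be1}. The image of the origin is central, and
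Theorem \ref{fibers} concludes the proof. This includes the case $\nu=0$. From now on we assume $a<\nu$, which gives
\begin{equation}\label{ineq}
2a+\tau<2\nu .
\end{equation}

\step{3}
For $m\geq1$, let $W_m$ be the normalized closure of the graph of $[m]\colon Q\to Q$ in $W\times_ZW$. The first projection $p_1$ is birational, and the second projection
$p_2$ has degree $m^{2a+\tau}$. The formula $(w,w')+g=(w+g,w'+mg)$ and the map $f\circ p_2$ make $W_m$ a $J$-variety, on which $p_2^*\xi$ is admissible.

By symmetry, $[m]^*\xi=m^2\xi$ on the generic fiber of $Q$. Hence
\[
m^2p_1^*\xi=p_2^*\xi-E,
\]
where $E$ is a $\Q$-Cartier divisor supported on the complement of an invariant dense open subset. The components of $E$ are invariant. So $E$ is admissible, and the normalizations of its
components are $J$-varieties of dimension $\nu-1$. Raise the equality to the power $\nu$ and push it forward by $f\circ p_2$. By induction, all terms containing $E$ give multiples of $o_H$. Therefore
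\begin{equation}\label{eigen}
m^{2\nu}\,(f p_2)_*(p_1^*\xi)^\nu\equiv m^{2a+\tau}f_*\xi^\nu\pmod{\Q\,o_H}.
\end{equation}

\step{4}
On a resolution of $W$, represent $\xi^\nu$ by a cycle $\sum n_i[y_i]$ with $y_i\in Q$. Since $\CH_0$ is a birational invariant of smooth projective varieties,
\[
(fp_2)_*(p_1^*\xi)^\nu=\sum n_i[f(my_i)]=:\Phi(m).
\]
The function $\Phi$ is a polynomial in $m$, and $\Phi(1)=f_*\xi^\nu$. By \eqref{eigen}, we have an identity of polynomials $m^{2\nu}\Phi(m)=m^{2a+\tau}\Phi(1)$ with coefficients in $\CH_0(X)/\Q\,o_H$.
By \eqref{ineq}, the coefficient of $m^{2a+\tau}$ on the left is zero. Hence $\Phi(1)\in\Q\,o_H$. \qed

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{main}]
The bundle of complete flags in $T_X$ is a $J$-variety, and the Chern roots of $T_X$ on it are linearized. Let $c$ be a monomial of degree $2n-j$ in the Chern classes.
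Then $c\cdot H^j$ is the push-forward of a polynomial in $H$ and the Chern roots. Proposition \ref{local} gives
\[
c\cdot H^j\in\Q\,o_H .
\]
In particular, $\td_{2n}(T_X)$ is a multiple of $o_H$. Its degree is $\chi(\cO_X)=n+1$, so $o_H=o_X$ for every ample $H$. The $j$-th powers of ample classes span
$\operatorname{Sym}^j(\Pic(X)\otimes\Q)$, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For $b_2\geq5$ the squares of primitive wall classes are bounded \cite{AV}. So the segment joining an ample class to an isotropic class in the closure of the positive cone crosses
finitely many walls \cite{MY}. Each chamber is a monodromy translate of the ample cone of a birational hyperk\"ahler model. Hence some birational model $X'$ has a non-zero nef isotropic class.
By \cite{O2,EM}, this class defines a Lagrangian fibration, and by \cite{O1} its base is $\PP^n$. Theorem \ref{main} applies to $X'$. By \cite{Ri1}, there is an isomorphism of graded rings
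$\CH^*(X)\cong\CH^*(X')$ which preserves Chern classes. The last assertion follows from Meyer's theorem on indefinite quadratic forms.
\end{proof}

\section{Examples and coisotropic subvarieties}

Theorem \ref{main} applies to all Beauville--Mukai systems with smooth total space, including those with non-reduced fibers. It also applies to their analogues on abelian surfaces and to the
intermediate Jacobian fibrations of Laza, Sacc\`a and Voisin \cite{LSV}. The proof shows that Lin's class depends neither on the polarization nor on the fibration. It also shows that
every point of a fiber with $a(b)=0$ represents $o_X$.

\medskip

Theorem \ref{fibers} has a second application. Let $S_iX$ be the set of points whose rational equivalence class in $X$ has dimension at least $i$. Voisin proved that $\dim S_iX\leq2n-i$, and that the
components of dimension $2n-i$ are algebraically coisotropic. She conjectured that equality holds for $0\leq i\leq n$ \cite[Conjecture 0.4]{V2}. For Lagrangian fibrations the case $i=n$ is due to Lin \cite{Lin}.
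For moduli spaces of stable objects on K3 surfaces, see \cite{SYZ}. The argument below relates Chern classes to the rank strata of $d\pi$, an idea which appears in \cite{V4}.

\begin{theorem}\label{coiso}
Let $0\leq i\leq n$, and suppose that $c_{2i}(X)\cdot L^{n-i}$ is non-zero in cohomology. Then $\dim S_iX=2n-i$.
\end{theorem}

\begin{proof}
By Lemma \ref{dual}, the set $B_j=\{b\mid a(b)\leq n-j\}$ has codimension at least $j$. By Theorem \ref{fibers}, $\pi^{-1}(B_i)\subset S_iX$. So it suffices to show that $B_i$ has codimension exactly $i$.

Suppose not. Then a general linear subspace $\PP^i\subset B$ misses $B_i$. Let $K_b\subset T_b^*B$ be the Lie algebra of the affine part of $P_b$. We can stratify $\PP^i$ so that on each stratum the spaces $K_b$ form a vector bundle
of some rank $j<i$. Such a stratum has dimension at most $i-j$.

Choose a Hermitian metric on $X$, and let $\sharp\colon\overline{T^*X}\to TX$ be the induced isomorphism. Consider the bundle map
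\[
\pi^*\bigl(T^*B\oplus\overline{T^*B}\bigr)\longrightarrow TX,\qquad(\eta,\eta')\mapsto v_\eta+(\pi^*\eta')^\sharp .
\]
The two summands have orthogonal images. Since stabilizers are affine, the kernel at any point of $X_b$ lies in $K_b\oplus\overline{K_b}$.

Take $2n-2i+1$ general smooth sections of $T^*B\oplus\overline{T^*B}$ over $\PP^i$. On a stratum of rank $j$, linear dependence modulo $K_b\oplus\overline{K_b}$ is a condition of complex codimension $2(i-j)>i-j$. So it never occurs.
The images of these sections span a trivial subbundle of rank $2n-2i+1$ in the restriction of $T_X$ to $\pi^{-1}(\PP^i)$. Hence $c_{2i}(X)$ restricts to zero there, and $c_{2i}(X)\cdot L^{n-i}=0$. This is a contradiction.
\end{proof}

By the Fujiki relations, the hypothesis of Theorem \ref{coiso} holds when the generalized Fujiki constant of $c_{2i}$ is non-zero. These constants are computed in \cite[\S4]{COT} for the K3$^{[n]}$ and Kummer types, and in
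\cite[\S4]{BS} for the two O'Grady types. They are all positive. So Voisin's conjecture holds, for all $i$, for every Lagrangian fibration of a known deformation type. For an arbitrary deformation type, we do not know whether these constants can vanish.

\medskip

The smoothness of the base is essential in Theorem \ref{fibers}. Let $A$ and $A'$ be abelian surfaces, and give $A\times A'$ a symplectic form for which both factors are Lagrangian. Consider the singular symplectic variety
$(A\times A')/\pm1$, fibered over $A'/\pm1$. All Hamiltonian fields of functions on the base vanish along the fiber over the origin. This fiber is the Kummer surface $A/\pm1$, and by Mumford's theorem its points are not all rationally equivalent.
Step 3 of Proposition \ref{quot} fails here, because the local monodromy $-1$ is not generated by reflections.

\end{document}
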